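\documentclass{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\ve}{\varepsilon}
\newcommand{\al}{\alpha}
\newcommand{\n}[1]{\Vert #1\Vert}
\newcommand{\lra}[1]{\langle #1\rangle}
\newcommand{\cs}{\mathcal S}
\newcommand{\cw}{\mathcal W}
\newcommand{\ck}{\mathcal K}
\newcommand{\cv}{\mathcal V}
\newcommand{\ce}{\mathcal E}
\newcommand{\sx}{\mathsf X}
\newcommand{\sy}{\mathsf Y}
\newcommand{\sz}{\mathsf Z}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Mean-field limits of the 3D focusing Bose gas]{Every curve is a mean-field limit of the focusing Bose gas on $\T^3$}
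\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the 3D focusing cubic NLS is not the mean-field limit of attractive bosons on $\T^3$ under the hypotheses that suffice in the defocusing case and in lower dimensions. In fact, every continuous curve of one-particle states is the limit of a sequence of many-body evolutions whose data are asymptotically factorized and have bounded energy per particle. The derivation remains false when all moments of the energy are bounded. The cause lies in the NLS itself: up to a time-dependent phase, its smooth solutions of a given mass are dense in $C_tL^2_x$ among all curves of that mass. This holds for every mass and on every bounded time interval.
\end{abstract}

\maketitle

\section{Introduction}

A gas of $N$ bosons forms a Bose-Einstein condensate when almost all of its particles occupy one quantum state. Let $\T^3=(\R/2\pi\Z)^3$, let $\psi_N(t)\in L^2_s(\T^{3N})$ be the symmetric wave function of the gas, and let
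$$\gamma_N^{(k)}(t)=\Tr_{k+1,\dots,N}|\psi_N(t)\rangle\langle\psi_N(t)|$$
be its marginal densities. Condensation in the state $\phi(t)$ means that
\begin{equation}\label{BEC}
\lim_{N\to\infty}\Tr\Big|\gamma_N^{(k)}(t)-|\phi(t)\rangle\langle\phi(t)|^{\otimes k}\Big|=0 .
\end{equation}
We consider $\psi_N(t)=e^{-itH_N}\psi_N(0)$, where
$$H_N=\sum_{j=1}^N-\Delta_{x_j}+\frac1{N-1}\sum_{i<j}V_N(x_i-x_j).$$
Here $V_N$ is the periodization of $N^{3\beta}V(N^\beta x)$, and $V\in C_c^\infty(\R^3)$ is real and even. For $0<\beta<1$ one expects the condensate to follow the cubic nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
i\partial_t\phi=-\Delta\phi+g|\phi|^2\phi,\qquad g=\int V .
\end{equation}
Throughout the paper we assume that $g<0$, which is the focusing case.

In its standard form, a derivation of the NLS says that \eqref{BEC} propagates from $t=0$ to later times if the energy per particle is bounded. Chen and Holmer proved focusing theorems of this form in 1D, from 3D to 1D, and in 2D \cite{CH1,CH2,CH3}. Shen \cite{Shen} proved one from 3D to 2D, under a condition on the confinement that lets the kinetic energy dominate the interaction. For the unconfined 3D gas, \cite{CH4} and \cite{Shen} both suggest, in view of collapse experiments such as \cite{Cornish}, that \eqref{NLS} may not be the mean-field limit. We show that under the standard hypotheses the limit need not satisfy any evolution equation.

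\begin{theorem}\label{main}
Assume $g<0$ and $\beta\in(0,1/3)$. Let $\phi:\R\to L^2(\T^3)$ be any continuous curve with $\n{\phi(t)}_{L^2}=1$, and let $E\in\R$. There are smooth initial data $\psi_N(0)\in L^2_s(\T^{3N})$ such that

$(i)$ $\n{\psi_N(0)}_{L^2}=1$;

$(ii)$ $\gamma_N^{(1)}(0)\to|\phi(0)\rangle\langle\phi(0)|$ in trace norm;

$(iii)$ $\lra{\psi_N(0),N^{-1}H_N\psi_N(0)}\to E$;

\noindent and \eqref{BEC} holds for all $k\ge1$, locally uniformly in $t\in\R$. If $(iii)$ is not required, the data can be taken to be exact product states.
\end{theorem}

No size condition is placed on $V$. For example, an arbitrarily weak attraction can carry the constant condensate to any prescribed state in an arbitrarily short time.

Since $N^{-1}H_N$ has no uniform lower bound, condition $(iii)$ is weak. We meet it by adding a vector of small norm and very large energy of the appropriate sign. The hierarchy method works with bounds on all moments of the energy, as in \cite[Theorem 1.3]{Shen}, and these cannot be arranged in the same way. They do not save the derivation either.

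\begin{definition}\label{def}
A smooth normalized solution $\phi$ of \eqref{NLS} on $[0,T]$ is \emph{mean-field stable} if \eqref{BEC} holds with $k=1$ and $t=T$ for every sequence of data satisfying $(i)$, $(ii)$ and

$(iii')$ $\n{(N^{-1}H_N)^k\psi_N(0)}_{L^2}\le1$ for all $k\ge1$, once $N$ is large.
\end{definition}

\begin{theorem}\label{moments}
Assume $g<0$, $\beta\in(0,2/3)$ and $T>0$. The initial values of the smooth normalized solutions on $[0,T]$ that are not mean-field stable are dense in the unit sphere of $L^2(\T^3)$. The same holds for all $\beta\in(0,1)$ if $(iii')$ is replaced by $|\lra{\psi_N(0),N^{-1}H_N\psi_N(0)}|\le1$.
\end{theorem}

Both theorems follow from a property of the NLS, which is the main result of the paper.

\begin{theorem}\label{PDE}
Let $g<0$, let $I$ be a compact interval, and let $\phi\in C(I;L^2(\T^3))$ satisfy $\n{\phi(t)}_{L^2}=1$. There are solutions $\phi_j\in C^\infty(I\times\T^3)$ of \eqref{NLS} with $\n{\phi_j(t)}_{L^2}=1$ such that
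$$\lim_{j\to\infty}\ \sup_{t\in I}\ \inf_{\theta\in\R}\ \n{e^{i\theta}\phi_j(t)-\phi(t)}_{L^2}=0 .$$
\end{theorem}

The $\phi_j$ are classical solutions, with no forcing and no potential. Their kinetic energies are in general unbounded, so there is no conflict with well-posedness in $H^1$. The data are finely tuned, we obtain no rate in $(ii)$, and we make no claim about typical data. The proof uses the periodic geometry and does not cover $\R^3$.

The defocusing NLS on $\R^3$ was derived under the standard hypotheses by Erd\H{o}s, Schlein and Yau \cite{ESY1,ESY2}, and on $\T^3$ by Sohinger \cite{Soh}. In the focusing 2D case the required energy estimates were improved by Lewin, Nam and Rougerie \cite{LNR}. For data with few excitations, larger ranges of $\beta$ in 2D were reached in \cite{NN2,BDN,Rei}.

In 3D, attractive interactions have been treated for small $\beta$ by Pickl \cite{Pickl} and Chong \cite{Chong}; see also Nam and Napi\'orkowski \cite{NN1}. These results require the data to be quantitatively close to a regular condensate. Our theorems show that this requirement cannot be replaced by $(ii)$ and an energy bound. We know of no earlier counterexample.

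On the PDE side, Christ \cite{Christ} used high frequencies to force low ones, and obtained non-unique generalized solutions of the periodic NLS below $L^2$; see \cite{Peng} for recent work on singular solutions. Control of the NLS by an external force is studied in \cite{Sar}, and by external potentials in \cite{DN,BCP,Ner}. In Theorem \ref{PDE} the solutions are smooth, the convergence is strong in $L^2$, and the control is exerted by a vanishing part of the solution itself.

\subsection{Outline of the proof of Theorem \ref{main}}
In Section \ref{S2} we show that the focusing NLS can imitate a potential $\rho(x-vt)\ge0$ which is constant along a rational direction. The extra mass needed is $\frac12\int\rho$, however concentrated $\rho$ is. This is the only step of Theorem \ref{PDE} that uses the sign of $g$.

In Section \ref{S31} we show that concentrated potentials with small integral can imitate large ones. Hence every potential can be imitated with as little mass as we wish. In Section \ref{S32} we choose a potential that drives a solution along the given curve, and this proves Theorem \ref{PDE}. Section \ref{S33} passes to the many-body problem by diagonal arguments. The Appendix collects the auxiliary lemmas.

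\section{Focusing solitons as external potentials}\label{S2}

Until Section \ref{S33}, we take $I=[0,T]$ and give $\T^3$ total measure one. Multiplying the solution by $|g|^{1/2}$, we may take $g=-1$, provided we allow an arbitrary mass. For a smooth real $\Phi(t,x)$, let $\cs_\Phi$ be the set of smooth solutions on $I\times\T^3$ of
$$i\partial_tu+\Delta u+|u|^2u+\Phi u=0 .$$
We use the pseudometric
$$\dist(u,u')=\sup_{t\in I}\inf_{\theta\in\R}\n{u(t)-e^{i\theta}u'(t)}_{L^2}.$$
A \emph{polynomial} is a trigonometric polynomial in $x$ whose coefficients are $C^1$ in $t$.

\begin{theorem}\label{key}
Let $\Phi$ be a smooth real polynomial, let $e\in\Z^3$ be primitive, and let $v\in\R^3$. Let $\rho\in C^\infty(\T^3)$ satisfy $\rho\ge0$ and $e\cdot\nabla\rho=0$. Then every $\phi\in\cs_{\Phi+\rho(x-vt)}$ satisfies
$$\dist(\phi,\cs_\Phi)^2\le\frac12\int\rho .$$
\end{theorem}

The proof occupies Sections \ref{S22}--\ref{S25}. Since $\dist$ ignores time-dependent phases, we may assume that $\Phi(t)$ has mean zero. For the same reason we may replace the equation by $\cw_\Phi(u)=0$, where
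$$\cw_\Phi(u)=i\partial_tu+\Delta u+\ck(u)+\Phi u,\qquad \ck(u)=\big(|u|^2-2\n{u}_{L^2}^2\big)u .$$

\subsection{Explanation of the construction}
A 3D soliton of width $r$ has mass of order $r$. We place many such solitons on closed lines of direction $e$, distributed with density $\rho$, and send them along the lines at high speed. The slow part of the solution then sees only their averaged density, which acts as the potential $\rho$.

There are two difficulties. First, the slow part pushes on the lines, which are light. We hold each line in place with three weak interference patterns. Second, the solitons are unstable, at a rate of order $r^{-2}$. We avoid any stability analysis by showing that an approximate solution with a small smooth error is always close to an exact one.

\subsection{Fast superpositions}\label{S22}
Let $A$ be the Wiener algebra, $\n{u}_A=\sum_k|\hat u(k)|$, and write $CA=C(I;A)$. Set
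$$\check u(t,k)=e^{i|k|^2t}\hat u(t,k),\qquad \n{f}_*=\sup_{t\in I}\sum_k\Big|\int_0^t\check f(t',k)\,dt'\Big| .$$
By Lemma \ref{stab}, polynomials that are bounded in $CA$ and satisfy $\n{\cw_\Phi(U)}_*\to0$ are asymptotic in $CA$ to smooth exact solutions. This use of $A$ follows Carles, Dumas and Sparber \cite{CDS}.

If $z_k=\check U(k)$, the corresponding coefficient of $\cw_\Phi(U)$ is
\begin{equation}\label{fourier}
i\dot z_k-|z_k|^2z_k+\sum_{\substack{k_1-k_2+k_3=k\\k_2\ne k_1,k_3}}z_{k_1}\bar z_{k_2}z_{k_3}e^{2it(k_1-k_2)\cdot(k_3-k_2)}+\sum_{\substack{k'+\xi=k\\ \xi\neq0}}\hat\Phi(\xi)z_{k'}e^{it(2k'\cdot\xi+|\xi|^2)} .
\end{equation}
A term $h(t)e^{i\Omega t}$, with $h\in C^1$ fixed, contributes $O(|\Omega|^{-1})$ to $\n{\cdot}_*$.

For $\ell\in\Z^3$, let $G_\ell w=e^{i(\ell\cdot x-|\ell|^2t)}w(t,x-2\ell t)$. This shifts $\check w$ by $\ell$. Let $\Pi_\ell$ be the projection onto the \emph{nonzero} frequencies orthogonal to $\ell$.

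\begin{lemma}\label{fast}
Let $w_\al$ be finitely many polynomials, and let $\ell_\al\in\Z^3$ satisfy
\begin{equation}\label{noangle}
(\ell_\al-\ell_{\al'})\cdot(\ell_{\al''}-\ell_{\al'})\ne0\qquad\text{whenever }\al'\notin\{\al,\al''\}.
\end{equation}
Define
\begin{equation}\label{avg}
f_\al=\cw_0(w_\al)+\Big(\Pi_{\ell_\al}\Phi+2\sum_{\al'\ne\al}\Pi_{\ell_\al-\ell_{\al'}}|w_{\al'}|^2\Big)w_\al .
\end{equation}
Then $U_\lambda=\sum G_{\lambda\ell_\al}w_\al$ satisfies $\n{\cw_\Phi(U_\lambda)-\sum G_{\lambda\ell_\al}f_\al}_*\to0$ as the integer $\lambda\to\infty$.
\end{lemma}

\begin{proof}
For large $\lambda$ the summands have disjoint spectra. Consider a cubic term of \eqref{fourier} with $k_1,k_2,k_3$ taken from the summands $\al,\al',\al''$. If $\al'\notin\{\al,\al''\}$, its time frequency is of order $\lambda^2$. If $\al=\al'\ne\al''$, it is of order $\lambda$ unless $k_1-k_2\perp\ell_{\al''}-\ell_{\al'}$. The case $\al''=\al'\neq\al$ is symmetric. A potential term acting on the summand $\al$ has time frequency of order $\lambda$ unless $\xi\perp\ell_\al$. The remaining terms are exactly those of \eqref{avg}.
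\end{proof}

\subsection{Cancelling a small error}\label{S23}
Put $m=\lceil T/\pi\rceil$ and $p=1/(16m)$. For a function $h(t)$ and a function $f(t,x)$, define
$$[h]=\inf\Big\{\sum_j|c_j|^p:\ h(t)=\sum_jc_je^{i\tau_jt}\text{ on }I,\ \tau_j\in\R\Big\},\qquad [f]=\sum_\xi[\hat f(\cdot,\xi)] .$$
Both quantities are subadditive, submultiplicative and homogeneous of degree $p$. They are unchanged by multiplication with $e^{i\tau t}$, and $[f]$ is unchanged by $G_\ell$ and by the substitution $x\to x-vt$. Further properties are listed in Lemma \ref{quasi}.

\begin{proposition}\label{cancel}
For every $B>0$ there are $\delta,C>0$, depending only on $B$ and $T$, with the following property. Let $U$ be a polynomial with $\sup_\xi[\hat U(\cdot,\xi)]\le B$, and let $f$ have finite spatial spectrum and $[f]\le\delta$. Then for every $\ve>0$ there is a polynomial $U'$ with
$$\n{U'-U}_{CA}\le C[f],\qquad \n{\cw_\Phi(U')-\cw_\Phi(U)+f}_*\le\ve .$$
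\end{proposition}

The constants do not depend on $\n{U}_{CA}$, which will be very large. The proof attaches nearly resonant parallelograms in general position, an idea related to the placement of rectangles in \cite{CKSTT} and to the mode mixing in \cite{Christ,Sar}.

\begin{lemma}\label{attach}
Let $U$ be a polynomial with spectrum in a finite set $F\ni\xi$, and put $z_0=\check U(\xi)$. Let $n\in\Z$, $z_1,z_2,z_3\in C^1(I)$ and $\ve>0$. There are $a,b\in\Z^3$ with $a\cdot b=n$ and $\xi+a,\ \xi+a+b,\ \xi+b\notin F$ such that the following holds. If $U'$ is obtained from $U$ by giving $\check U'$ the values $z_1,z_2,z_3$ at these three points, then the coefficients \eqref{fourier} increase by
\begin{align*}
&2z_1\bar z_2z_3e^{2int}&&\text{at }\xi,\\
&i\dot z_1-|z_1|^2z_1+2z_0z_2\bar z_3e^{-2int}&&\text{at }\xi+a,\\
&i\dot z_2-|z_2|^2z_2+2\bar z_0z_1z_3e^{2int}&&\text{at }\xi+a+b,\\
&i\dot z_3-|z_3|^2z_3+2z_0z_2\bar z_1e^{-2int}&&\text{at }\xi+b,
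\end{align*}
up to an error of $\n{\cdot}_*$ norm at most $\ve$.
\end{lemma}

\begin{proof}
The time frequencies of the new terms in \eqref{fourier} are polynomial functions on the irreducible quadric $\{a\cdot b=n\}$. Those of the potential terms are nonconstant. A new cubic term has frequency
$$2(\sigma_1a+\sigma_2b+d)\cdot(\sigma_1'a+\sigma_2'b+d'),\qquad \sigma_i,\sigma_i'\in\{0,\pm1\},\quad d,d'\in\Z^3.$$
Neither factor vanishes identically, and at least one is nonconstant. The product is constant on the quadric only if it has the form $c\,a\cdot b+c'$, that is, only if
$$\sigma_i\sigma_i'=0,\qquad \sigma_id'+\sigma_i'd=0\qquad(i=1,2).$$
This forces the two factors to be $\pm a$ and $\pm b$. Such terms come from the four corners of the parallelogram, and they are the displayed ones.

The integer points are Zariski dense in the quadric. Indeed, the primitive vectors $a$ are Zariski dense in $\mathbb C^3$, and for each of them the solutions $b$ form an affine lattice of rank two. So we can avoid any finite number of level sets of the nonconstant frequencies. These frequencies are integer valued, so all of them can be made as large as we like. The terms with $k_1=k_3$ show that the new points are then distinct and outside $F$.
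\end{proof}

\begin{proof}[Proof of Proposition \ref{cancel}]
We always include the spectrum of $f$ in $F$. We apply Lemma \ref{attach} finitely many times, and make the sum of its errors as small as needed. It suffices to treat one frequency $\xi$ of $f$. The coefficient $z_0=\check U(\xi)$ never changes. Constants may depend on $B$ and $T$.

\emph{Step 1. Producing one exponential.} Let $n\in\Z$, and let $c\in\mathbb C\setminus\{0\}$ and $\sigma\ge0$ be small. Put $\al=(|c|/2)^{1/3}$ and $Z=z_0e^{-2int}$. Attach at $\xi$ a parallelogram with parameter $n$ and amplitudes $(\al y_1,\al y_2,\al y_1)$. At its vertex $\xi+a+b$, attach a second one with parameter $0$ and amplitudes $(\al y_3,y_5,y_4)$. The displayed terms at the six new points vanish if
\begin{align*}
i\dot y_1&=\al^2|y_1|^2y_1-2\al Zy_2\bar y_1,&
i\dot y_4&=|y_4|^2y_4-2\al^2y_2y_5\bar y_3,\\
i\dot y_2&=\al^2|y_2|^2y_2-2\al\bar Zy_1^2-2y_3y_4\bar y_5,&
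i\dot y_5&=|y_5|^2y_5-2\al^2\bar y_2y_3y_4,\\
i\dot y_3&=\al^2|y_3|^2y_3-2y_2y_5\bar y_4 .
\end{align*}
If the terms containing $\al$ are dropped, this system has the solution
$$y_1=1,\qquad y_2=y_3=\frac{\bar c}{|c|}e^{i\sigma t},\qquad y_4=y_5=\sqrt{\sigma/2}\,e^{-i\sigma t/2}.$$
Consider the Picard map of the full system, with the same initial values, on the ball of radius $\ve_0$ around this solution in the complete metric $\max_i[y_i-y_i']$. Assume $\sigma^{p/2}\le\ve_0$. Every term contains a factor $\al$ or at least two factors from $y_4,y_5$. By Lemma \ref{quasi}, the map therefore has Lipschitz constant $C(\ve_0+\al^p)$, and it moves the center by at most $C\al^p$. For a small fixed $\ve_0$, it has a fixed point within $C\al^p$ of the center.

The term $2\al^3y_1^2\bar y_2e^{2int}$ produced at $\xi$ thus equals
\begin{equation}\label{emit}
ce^{i(2n-\sigma)t}+h',\qquad[h']\le C|c|^{4p/3}.
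\end{equation}
The added modes have $CA$ norm at most $C(|c|^{1/3}+\sigma^{1/2})$.

\emph{Step 2. Producing $ct^le^{2int}$ for $0\le l\le m$.} Put $\sigma=|c|^{2p}$, and replace $t^l$ by $((1-e^{-i\sigma t})/(i\sigma))^l$. This causes an error $O(|c|\sigma)$ in every $C^k$ norm. The result is a sum of exponentials $e^{i(2n-j\sigma)t}$, $0\le j\le l$, with coefficients $O(|c|\sigma^{-m})=O(|c|^{7/8})$. We produce each of them by \eqref{emit}. The total error has
$$[\,\cdot\,]\le C|c|^{p(1+2p)}+C|c|^{7p/6}\le C|c|^{p(1+2p)},$$
and the added modes have $CA$ norm at most $C(|c|^{7/24}+|c|^p)\le C|c|^p$.

\emph{Step 3. Iteration.} Let $h=\check f(\xi)$. By Lemma \ref{quasi},
$$-h=\sum_jc_jt^{l_j}e^{2in_jt},\qquad\sum_j|c_j|^p\le C[h].$$
Keep finitely many terms, so that the rest has $[\,\cdot\,]\le[h]/4$, and produce them by Step 2. If $\delta$ is small, the sum $h_1$ of $h$ and the produced terms satisfies $[h_1]\le[h]/2$. The added modes have $CA$ norm at most $C[h]$. We repeat this with $h_1$, and so on. The added norms form a geometric series. After finitely many rounds the remainder is as small as we like in the supremum norm, and hence in $\n{\cdot}_*$.
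\end{proof}

\subsection{Lines of solitons}\label{S24}
We may assume that $\bar\rho=\int\rho>0$. In this subsection we use the coordinate $x-vt$, again written $x$. Then $i\partial_t+\Delta$ becomes $D=i\partial_t-iv\cdot\nabla+\Delta$. After a change of phase, the function $\phi$ of Theorem \ref{key} satisfies
\begin{equation}\label{phieq}
D\phi+\ck(\phi)+(\Phi+\rho-\bar\rho)\phi=0\qquad\text{on }I.
\end{equation}
We extend $\phi$ and $\Phi$ smoothly to $t\in\R$, with compact support.

Let $Q$ be the positive radial Schwartz solution of $\Delta Q-Q+Q^3=0$ on $\R^3$. Put $L_+=-\Delta+1-3Q^2$ and $L_-=-\Delta+1-Q^2$. By \cite{Wei,Kwong},
\begin{equation}\label{ker}
\ker L_+=\operatorname{span}\{\partial_1Q,\partial_2Q,\partial_3Q\},\qquad\ker L_-=\operatorname{span}\{Q\}.
\end{equation}

\subsubsection{Parameters}
We use $M$ lines, each with $n$ solitons of width $r$, and let $M\to\infty$. Set
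$$K=3+2/p,\qquad n=M^K,\qquad \Lambda=M^{p/10},\qquad q=24(K+1),$$
and define $r\sim M^{-K-1}$ by $2(2\pi)^{-3}Mnr\n{Q}_{L^2}^2=\bar\rho$.

Choose $X_1,\dots,X_M\in\T^3$ independently with density $\rho/\bar\rho$, and put $\mu(\xi)=\frac{\bar\rho}M\sum_je^{-i\xi\cdot X_j}$. The moment inequality for sums of bounded independent variables gives $\mathbb E|\mu(\xi)-\hat\rho(\xi)|^q\le CM^{-q/2}$. Also $\sum_{\xi\perp e}(1+r|\xi|)^{-q}\le Cr^{-2}$. So, with probability tending to one,
\begin{equation}\label{sample}
\big\Vert(1+r|\xi|)^{-1}(\mu-\hat\rho)\big\Vert_{\ell^q(\Z^3\cap e^\perp)}\le M^{-1/3}.
\end{equation}
With probability $1-O(M^{-2})$, the closed lines $X_j+\R e$ are at mutual distance at least $M^{-2}$. We fix points with both properties.

Next choose a basis $d_1,d_2,d_3$ of $\Z^3$ with $d_1\cdot e=d_2\cdot e=0$ and $d_3\cdot e=1$. Since $rn\to0$, there are multiples $n'$ of $n$ such that $rn'$ tends to a prescribed small positive number. Put
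$$\xi_1=n'd_3+d_1,\qquad\xi_2=n'(d_3+d_2)+d_1,\qquad\xi_3=n'(d_3+d_1)+d_2 .$$
These vectors are primitive, and $\xi_a\cdot e=n'$. The vectors $\kappa_a=r\xi_a$ converge to three linearly independent vectors, so short that $\widehat{Q^2}(\kappa)=\int Q^2e^{-i\kappa\cdot y}dy$ is positive at each of them.

Let $\Gamma=2\pi(\Z^3+\Z e/n)$. For a function $F$ on $\R^3$, set
$$\mathcal T_jF(x)=\sum_{\gamma\in\Gamma}F\Big(\frac{x-X_j-\gamma}r\Big).$$
Given profiles $W_j(t,y)$, let $R_j$ be the average of $2r^{-2}\mathcal T_j|W_j|^2$ along the direction $e$, and let $R=\sum R_j$. The spectrum of $R_j$ lies in $e^\perp$, where
\begin{equation}\label{Rj}
\hat R_j(\xi)=\frac{\bar\rho}{M\n{Q}_{L^2}^2}\,e^{-i\xi\cdot X_j}\,\widehat{|W_j|^2}(r\xi).
\end{equation}

\subsubsection{The profile equations}
Let $P$ project onto the spatial frequencies $|\xi|>\Lambda$. Let $S$ be the multiplier $\chi(\tau/\Lambda)$ in the time frequency $\tau$, where $\chi\in C_c^\infty(\R)$ equals one near zero. We look for
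$$u=\phi+\eta,\quad\eta=P\eta,\qquad W_j=Q+\zeta_j,$$
and for real functions $\omega_j(t)$, $c_{ja}(t)$, $\nu_j(t)$, where $a=1,2,3$. Write
\begin{gather*}
\mathcal G=\ck(u)-\ck(\phi)+(\Phi+\rho-\bar\rho)\eta+(R-\rho)u,\\
\cv=\Pi_e(\Phi+2|u|^2),\qquad\cv_j(t,y)=\cv(t,X_j+ry).
\end{gather*}
The equations are
\begin{gather}
\Delta\eta+P\big(iS\partial_t\eta-iv\cdot\nabla\eta+\mathcal G\big)=0,\label{E1}\\
ir^2S\partial_t\zeta_j+\Delta W_j-W_j+|W_j|^2W_j+\Big(r^2\cv_j+\omega_j+\sum_ac_{ja}\sin(\kappa_a\cdot y)+i\nu_j\Big)W_j=0,\label{E2}\\
\n{W_j}_{L^2}=\n{Q}_{L^2},\qquad\re\int\zeta_j\nabla Q=0,\qquad\im\int\zeta_jQ=0 .\label{E3}
\end{gather}
Since $S\partial_t$ is bounded, this is an elliptic Lyapunov-Schmidt problem, of the kind introduced for the NLS in \cite{FW}.

Fix a large integer $s$. Constants may depend on $s$, but not on $M$ or $j$. We use the norms
$$\n{u}_\sx=\n{(1+r|\xi|)^s\hat u}_{\ell^1},\qquad\n{F}_\sy=\n{(1+r|\xi|)^s\hat F}_{\ell^q},\qquad\n{\zeta}_\sz=\n{\lra y^s\zeta}_{H^{s+2}(\R^3)},$$
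where elements of $\sy$ have spectrum in $e^\perp$. The spaces $\sx$ and $\sz$ are algebras.

\begin{lemma}\label{solve}
Write $\mathbf z_j=(\zeta_j,\omega_j,c_j,\nu_j)$. For large $M$, the system \eqref{E1}--\eqref{E3} has a solution with
$$\n{\eta}_{C^s(\R;\sx)}+\n{R-\rho}_{C^s(\R;\sy)}\le CM^{-1/3},\qquad\n{\mathbf z_j}_{C^s(\R;\sz\times\R^5)}\le Cr^2 .$$
\end{lemma}

\begin{proof}
The lattice $\Z^3\cap e^\perp$ has rank two, so $\sum_{\xi\perp e}\lra{\xi+k}^{-2q'}$ is bounded uniformly in $k$, where $q'=q/(q-1)$. H\"older's inequality gives
\begin{equation}\label{prod}
\n{\Delta^{-1}P(Fu)}_\sx\le C\n{F}_\sy\n{u}_\sx .
\end{equation}
If all $W_j=Q$, then $\hat R=\mu\,\widehat{Q^2}(r\xi)/\widehat{Q^2}(0)$. By \eqref{sample} and the smoothness of $\rho$, we then have $\n{R-\rho}_\sy\le CM^{-1/3}$. By \eqref{Rj}, the map $(\zeta_j)\mapsto R\in\sy$ has Lipschitz constant $Cr^{-2/q}$ with respect to $\max_j\n{\zeta_j}_\sz$ on bounded sets.

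Write $\zeta=\zeta'+i\zeta''$ with $\zeta',\zeta''$ real. Without the terms containing $r^2$, the linear part of \eqref{E2}--\eqref{E3} is
$$\mathcal L\mathbf z=\Big(-L_+\zeta'-iL_-\zeta''+\big(\omega+\textstyle\sum_ac_a\sin(\kappa_a\cdot y)+i\nu\big)Q,\ \int\zeta'Q,\ \int\zeta'\nabla Q,\ \int\zeta''Q\Big).$$
It maps $\sz\times\R^5$ to $\lra y^{-s}H^s\times\R^5$. It is a compact perturbation of the isomorphism $(\Delta-1)\oplus\mathrm{id}$, so it has index zero.

Suppose $\mathcal L\mathbf z=0$. Pairing the real part with $\nabla Q$ gives $\sum c_a\kappa_a\widehat{Q^2}(\kappa_a)=0$, so $c=0$. Pairing it with $Q+y\cdot\nabla Q$ gives $\omega=0$, because
$$L_+(Q+y\cdot\nabla Q)=-2Q,\qquad\int Q(Q+y\cdot\nabla Q)=-\tfrac12\n{Q}_{L^2}^2\neq0 .$$
Pairing the imaginary part with $Q$ gives $\nu=0$. Then \eqref{ker} and the constraints give $\zeta=0$. This argument also applies at the limits of the $\kappa_a$, so $\mathcal L^{-1}$ is bounded uniformly for large $M$.

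Now apply $\Delta^{-1}$ to \eqref{E1} and $\mathcal L^{-1}$ to \eqref{E2}--\eqref{E3}, to obtain a fixed point problem. All the bounds above hold with $C^s$ norms in time, by the Leibniz rule. In these norms $S\partial_t$ has norm $O(\Lambda)$, and $\Delta^{-1}P$ has norm at most $\Lambda^{-2}$. The image of the origin has $\eta=O(M^{-1/3})$, by \eqref{prod}, and $\mathbf z_j=O(r^2)$. On the set $\n{\eta}\le C_1M^{-1/3}$, $\n{\mathbf z}:=\max_j\n{\mathbf z_j}\le C_1r^2$, the Lipschitz constants are
$$\eta\to\eta:\ C(\Lambda^{-1}+M^{-1/3}),\qquad\mathbf z\to\eta:\ Cr^{-2/q},\qquad\eta\to\mathbf z:\ Cr^2,\qquad\mathbf z\to\mathbf z:\ Cr^2\Lambda .$$
For a large fixed $C_1$ and large $M$, the map therefore preserves this set. It is a contraction for the norm $\n{\eta}+r^{-1}\n{\mathbf z}$.
\end{proof}

\subsubsection{The multipliers}
Let $k=k(s)<s$ be an integer that tends to infinity slowly with $s$. We call a function \emph{negligible} if its $C^k$ norm is $O(M^{-k})$. We take $s$ so large that $k$ exceeds the finitely many thresholds needed below, which depend only on $p$.

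Recall that $r$ and $\Lambda$ are comparable to fixed powers of $M$. The operator $(1-S)\partial_t$ has norm $O(\Lambda^{k+1-s})$ from $C^s$ to $C^k$, so all terms containing $(1-S)\partial_t\eta$ or $(1-S)\partial_t\zeta_j$ are negligible. Distinct solitons are at distance at least $cMr$, and $W_j$ decays like $\lra y^{-s}$ together with its derivatives of order at most $s$. So all overlaps between distinct solitons, or between distinct lines, are negligible.

By \eqref{phieq} and \eqref{E1}, we have on $I$
\begin{equation}\label{ueq}
Du+\ck(u)+(\Phi+R-\bar\rho)u=(1-P)\mathcal G+i(1-S)\partial_t\eta .
\end{equation}
By Lemma \ref{solve}, each of the $O(\Lambda^3)$ Fourier coefficients of $(1-P)\mathcal G$ is $O(M^{-1/3})$ in $C^s$.

\begin{lemma}\label{force}
The functions $r^{-k-3}\nu_j$ are negligible, and $\n{c_{ja}}_{C^k(I)}\le Cr^3M^3$.
\end{lemma}

\begin{proof}
Multiply \eqref{E2} by $\bar W_j$, integrate, and take the imaginary part. Since $\n{W_j}_{L^2}$ is constant,
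$$\nu_j\n{Q}_{L^2}^2=r^2\re\int\bar W_j(1-S)\partial_t\zeta_j .$$
This proves the first claim. In the rest of the proof, all bounds hold on $I$ with $k$ time derivatives.

Multiply \eqref{E2} by $\nabla\bar W_j$, integrate, and take the real part. The time derivative and $\nu_j$ contribute $O(r^4)$, and the other translation invariant terms vanish. Hence
\begin{align*}
\sum_ac_{ja}\kappa_a\int_{\R^3}\cos(\kappa_a\cdot y)|W_j|^2&=-r^2\int_{\R^3}|W_j|^2\nabla_y\cv_j+O(r^4)\\
&=-\frac{r^3M\n{Q}_{L^2}^2}{\bar\rho}\int_{\T^3}R_j\nabla(\Phi+2|u|^2)+O(r^4).
\end{align*}
The matrix acting on $c_j$ is uniformly invertible. It therefore suffices to show that
\begin{equation}\label{flux}
\int R_j\nabla|u|^2=O(M^2).
\end{equation}

By \eqref{ueq}, we have $\Delta u+Ru=iv\cdot\nabla u+b$, where $u$ and $b$ are bounded in $L^\infty$ and $R$ is bounded in $L^1$. Differentiate this equation $l\le k$ times in $t$ and pair it with $\partial_t^lu$. This gives $\n{\nabla\partial_t^lu}_{L^2}\le C$.

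Let $\chi_j$ equal one within distance $M^{-2}/4$ of the $j$th line and vanish beyond distance $M^{-2}/2$, with $|\nabla\chi_j|\le CM^2$. Then $\chi_jR-R_j$ is negligible. Pairing the equation with $2\chi_j\partial_iu$ gives
$$\int\chi_jR\,\partial_i|u|^2=\int2\re\big(\chi_j(iv\cdot\nabla u+b)\partial_i\bar u+(\nabla\chi_j\cdot\nabla u)\partial_i\bar u\big)-\partial_i\chi_j|\nabla u|^2=O(M^2),$$
which proves \eqref{flux}.
\end{proof}

\subsection{Proof of Theorem \ref{key}}\label{S25}
Put $w_0=u$ and, for $1\le j\le M$,
$$w_j=e^{i\theta_j(t)}r^{-1}\mathcal T_j\big(e^{irv\cdot y/2}W_j\big),\qquad\dot\theta_j=r^{-2}(1-\omega_j)+\tfrac14|v|^2-\bar\rho .$$
Up to negligible terms, $2\n{w_j}_{L^2}^2=\bar\rho/M$ and $2\Pi_e|w_j|^2=R_j-\bar\rho/M$. By \eqref{ueq} and Lemma \ref{quasi},
\begin{equation}\label{f0}
f_0:=Dw_0+\ck(w_0)+\Big(\Phi+2\sum_{j\ge1}\Pi_e|w_j|^2\Big)w_0
\end{equation}
satisfies $[f_0]\le C\Lambda^3M^{-p/3}+o(1)=o(1)$.

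The functions $\cv$ and $\sin(\xi_a\cdot(x-X_j))$ are $\Gamma$-periodic, and
$$D(e^{iv\cdot x/2}F)=e^{iv\cdot x/2}\big(i\partial_t+\Delta+\tfrac14|v|^2\big)F.$$
Hence \eqref{E2} and Lemma \ref{force} show that
\begin{equation}\label{fj}
f_j:=Dw_j+\ck(w_j)+\Big(\cv+2\sum_{i\ne0,j}\Pi_e|w_i|^2+r^{-2}\sum_ac_{ja}\sin(\xi_a\cdot(x-X_j))\Big)w_j
\end{equation}
is negligible. In particular $\sum_{j\ge1}[f_j]=o(1)$. From now on we use the original coordinate $x$.

\subsubsection{Holding the lines in place}
We must supply the sine potentials in \eqref{fj}. Since $\xi_a$ is primitive, there is $k_a\in\Z^3$ with
$$\big||k_a+\xi_a|^2-|k_a|^2-v\cdot\xi_a\big|\le1 .$$
Put $\epsilon^2=rM^3$ and
$$w_{ja}=\epsilon\,e^{i(k_a\cdot x-|k_a|^2t)}\Big(1+\frac{c_{ja}(t)}{4ir^2\epsilon^2}\,e^{i\xi_a\cdot(x-vt-X_j)}\Big).$$
The nonzero frequencies of $2|w_{ja}|^2$ give exactly $r^{-2}c_{ja}\sin(\xi_a\cdot(x-vt-X_j))$. By Lemma \ref{force} and the choice of $k_a$,
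$$[w_{ja}]+[(i\partial_t+\Delta)w_{ja}]\le C\epsilon^p.$$

Let $\Pi^a$ project onto the frequencies $l\xi_a$, $l\ne0$. The coefficient of $r^{-2}\mathcal T_j|W_j|^2$ at $l\xi_a$ is given by the formula \eqref{Rj}, so it is $O(|l|^{-s})$ in $C^s$. Hence $[\Pi^a|w_j|^2]\le C$, and
\begin{equation}\label{fja}
f_{ja}:=\cw_0(w_{ja})+2\big(\Pi^a|w_j|^2\big)w_{ja}
\end{equation}
satisfies $\sum_{j,a}[f_{ja}]\le CM\epsilon^p\le CM^{-p/2}$.

Let $\al$ run over the indices $0$, $j$ and $ja$. We have shown that $\sum_\al[f_\al]\to0$ as $M\to\infty$. Each Fourier coefficient of each $w_\al$ is an exponential $e^{i\tau t}$ times a function bounded in $C^k(I)$, since $r^{-2}\omega_j$ is bounded in $C^s$. So $\sup_{\al,\xi}[\hat w_\al(\xi)]\le B$, with $B$ independent of $M$.

For each $M$ we replace $w_0,\dots,w_M$ by Fourier truncations of very high order. These facts persist, and all the $w_\al$ are now polynomials.

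\subsubsection{Choosing the velocities}
Put $\ell_j=je$ for $0\le j\le M$, and $\ell_{ja}=je+\ell'_{ja}$ with $\ell'_{ja}\in\Z^3\cap\xi_a^\perp$. Let $F$ be the finite set of nonzero frequencies of $\Phi$ and of the $|w_\al|^2$. We require \eqref{noangle}, and also
\begin{equation}\label{generic}
(\ell_{ja}-\ell_\al)\cdot\xi\ne0\quad\text{for }\xi\in F\text{ and }\al\ne ja,\qquad\text{unless }\al=j\text{ and }\xi\in\Z\xi_a .
\end{equation}
These are finitely many polynomial conditions on the $\ell'_{ja}$. It suffices to check that none of the expressions vanishes identically.

Consider \eqref{noangle}. If $\al'$ is a double index, the expression contains $|\ell'_{\al'}|^2$. Otherwise, according to whether none, one or both of $\al,\al''$ are double, it contains a nonzero multiple of $|e|^2$, of some $e\cdot\ell'_{ja}$, or of $\ell'_\al\cdot\ell'_{\al''}$. None of these vanishes identically, because $e$ is not parallel to $\xi_a$ and two planes in $\R^3$ are never orthogonal subspaces.

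Consider \eqref{generic}. The expression depends on $\ell'_{ja}$ unless $\xi\in\Z\xi_a$. In that case it depends on $\ell'_\al$ if $\al=j'a'$ with $a'\ne a$. In all remaining cases it equals $(j-j')e\cdot\xi$ with $j'\ne j$, which is nonzero.

With this choice, the functions \eqref{avg} are exactly \eqref{f0}, \eqref{fj} and \eqref{fja}.

\subsubsection{Conclusion}
Fix a large $M$, so that $\sum[f_\al]\le\delta(B,T)$. Take $U_\lambda$ from Lemma \ref{fast}. For large $\lambda$, apply Proposition \ref{cancel} with $f=\sum G_{\lambda\ell_\al}f_\al$ and $\ve=1/\lambda$. The resulting polynomials $U'_\lambda$ are bounded in $CA$ as $\lambda\to\infty$, and $\n{\cw_\Phi(U'_\lambda)}_*\to0$. By Lemma \ref{stab}, $\dist(U'_\lambda,\cs_\Phi)\to0$. The summands of $U_\lambda$ are orthogonal, so
$$\dist(\phi,\cs_\Phi)\le\sup_{t\in I}\n{w_0-\phi}_{L^2}+\sup_{t\in I}\Big(\sum_{\al\ne0}\n{w_\al}_{L^2}^2\Big)^{1/2}+C\sum_\al[f_\al].$$
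The right side tends to $(\bar\rho/2)^{1/2}$ as $M\to\infty$. This proves Theorem \ref{key}. \qed

\section{Amplification, Tracking, and the Many-Body Limit}

\subsection{Amplification of small potentials}\label{S31}
In two dimensions, a narrow well of small integral can be close to resonance. This is the mechanism behind planar point interactions \cite{AGHH}. We use a periodic array of such wells, as an attractive counterpart of the perforated domains of Cioranescu and Murat \cite{CM}.

\begin{theorem}\label{amp}
Let $\Phi,e,v$ be as in Theorem \ref{key}, and let $\Psi\in C^\infty(\T^3)$ satisfy $\Psi\ge0$ and $e\cdot\nabla\Psi=0$. Then $\dist(\phi,\cs_\Phi)=0$ for every $\phi\in\cs_{\Phi+\Psi(x-vt)}$.
\end{theorem}

\begin{proof}
Assume $\Psi\not\equiv0$ and fix $L\ge2$. We construct smooth $\rho_n\ge0$, constant along $e$, such that
$$\int\rho_n\le2/L,\qquad\dist(\phi,\cs_{\Phi+\rho_n(x-vt)})\to0 .$$
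Theorem \ref{key} then gives $\dist(\phi,\cs_\Phi)\le L^{-1/2}$, and $L$ is arbitrary. We work again in the coordinate $x-vt$.

Functions constant along $e$ are functions on a flat 2-torus. Its Green function is $-c\log|x|+O(1)$ with $c>0$. Let $\sigma_\delta\ge0$ be a standard mollifier on this torus, of radius $\delta$ and mean one. The mean zero solution of $-\Delta F_\delta=\sigma_\delta-1$ satisfies
$$F_\delta=-c\log\max(|x|,\delta)+O(1).$$
Choose $\delta$ with $c\log(1/\delta)=Ln^2$, and set $s_n(x)=\sigma_\delta(nx)$ and $\chi_n(x)=n^{-2}F_\delta(nx)$. Then
$$-\Delta\chi_n=s_n-1,\qquad-o(1)\le\chi_n\le L+o(1),\qquad\chi_n=L+o(1)\text{ on }\operatorname{supp}s_n,\qquad\n{\chi_n}_{L^2}\to0 .$$
For large $n$, define
$$h_n=1+\Psi\chi_n,\qquad\rho_n=\frac{\Psi s_n}{h_n},\qquad b=\frac1{2\n{\Psi}_{L^\infty}} .$$
We have $0\le\rho_n\le s_n/(\chi_n+2b)$, so $\int\rho_n\le2/L$.

For smooth $H>0$ one has $\int|\nabla z|^2\ge\int(-\Delta H/H)|z|^2$. Take $H=\chi_n+b$. The ratio $(\chi_n+b)/(\chi_n+2b)$ is at most $1-\kappa$, for some $\kappa>0$ independent of $n$. Therefore
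\begin{equation}\label{coercive}
\int\rho_n|z|^2\le(1-\kappa)\n{\nabla z}_{L^2}^2+C\n{z}_{L^2}^2 .
\end{equation}

Put $a=h_n\phi$ and $F=\Psi\phi$. In the equation for $a$, the terms $-\Psi\phi$, $F\Delta\chi_n$ and $\rho_na$ cancel. What remains is
\begin{align*}
E_n&:=Da+|a|^2a+(\Phi+\rho_n)a\\
&=\chi_n(i\partial_tF-\Delta F+\Phi F)+\nabla\cdot\big(\chi_n(2\nabla F-ivF)\big)+(h_n^3-1)|\phi|^2\phi .
\end{align*}
Thus $\ve_n=\n{E_n}_{C^1(I;H^{-1})}\to0$. Moreover $a$ and $\partial_ta$ are uniformly bounded, and $a\to\phi$ in $C(I;L^2)$.

Let $a+z$ be the local smooth solution with potential $\Phi+\rho_n$ and $z(0)=0$. The equation for $z$ is Hamiltonian, with the time-dependent energy
$$\mathcal H=\int|\nabla z|^2+i\bar z\,v\cdot\nabla z-(\Phi+\rho_n)|z|^2-\Big(\tfrac12|a+z|^4-\tfrac12|a|^4-2\re(|a|^2a\bar z)\Big)-2\re(E_n\bar z).$$
The expression in parentheses is $O(|z|^2+|z|^4)$, and its explicit time derivative is $O(|z|^2+|z|^3)$. Since $\rho_n$ is real and independent of $t$,
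$$\Big|\frac{d\mathcal H}{dt}\Big|+\Big|\frac d{dt}\n{z}_{L^2}^2\Big|\le C\big(\n{z}_{H^1}^2+\n{z}_{H^1}^3+\ve_n^2\big).$$
By \eqref{coercive}, for a large $C'$ the quantity $\mathcal H+C'(\n{z}_{L^2}^2+\ve_n^2)$ is comparable to $\n{z}_{H^1}^2+\ve_n^2$, as long as $\n{z}_{H^1}$ is small. All constants are independent of $n$. Gronwall's inequality and continuity give $\n{z}_{H^1}\le C\ve_n$ for as long as the solution exists in $I$.

A smooth solution of the cubic NLS on $\T^3$ can be continued while its $H^1$ norm is bounded. This is the subcritical local theory of \cite{Bou}, with persistence of regularity as in \cite{BGT}. A smooth potential does not affect that theory, being bounded on every $L^2_tH^s_x$. So $a+z$ is smooth on all of $I$, and it converges to $\phi$ in $C(I;L^2)$.
\end{proof}

\subsection{Tracking an arbitrary curve}\label{S32}
A nonvanishing function solves the NLS with some real potential exactly when it satisfies the continuity equation. We enforce that equation with small ripples that carry a current, in the spirit of convex integration for transport equations \cite{MS}.

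\begin{lemma}\label{track}
Let $u_*\in C(I;L^2)$ have constant positive norm, and let $\ve>0$. There are a smooth real $\Phi$ and $u\in\cs_\Phi$ with $\n{u-u_*}_{C(I;L^2)}\le\ve$.
\end{lemma}

\begin{proof}
Take a fine partition $(t_j)$ of $I$. Write $u_*(t_j)=a_je^{i\Theta_j}$, with $a_j\ge0$ and bounded real $\Theta_j$ such that $|\Theta_{j+1}-\Theta_j|\le\pi$. Interpolate $a_j$ and $\Theta_j$ linearly in $t$. On $[t_j,t_{j+1}]$, the result differs pointwise from $u_*(t_j)$ by at most $3|u_*(t_{j+1})-u_*(t_j)|$. Now mollify the amplitude and the phase, add a small constant to the amplitude, and normalize. We may thus assume that $u_*=\sqrt\varrho\,e^{i\Theta}$, with $\varrho>0$ and $\Theta$ smooth and $\int\varrho$ constant.

Write $\partial_t\varrho+2\nabla\cdot(\varrho\nabla\Theta)=-\nabla\cdot J$ with $J$ smooth. Adding a constant vector, we make all components $J_l$ positive. Put $\al_l=(J_l/\varrho)^{1/2}$, $\theta_l=nx_l-2n^2t$, and
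$$\varrho_n=\varrho+n^{-3/2}\sum_l\partial_l(\varrho\al_l\sin\theta_l),\qquad\Theta_n=\Theta+n^{-1/2}\sum_l\al_l\sin\theta_l .$$
These converge uniformly to $\varrho$ and $\Theta$. We have $\partial_t\varrho_n+2\nabla\cdot(\varrho_n\nabla\Theta_n)=\nabla\cdot J^n$, where
\begin{align*}
J^n_l&=-J_l+n^{-3/2}\partial_t(\varrho\al_l\sin\theta_l)+2(\varrho_n\partial_l\Theta_n-\varrho\,\partial_l\Theta)\\
&=-J_l+2\varrho\al_l\cos\theta_l\sum_{l'}\al_{l'}\cos\theta_{l'}+O(n^{-1/2}).
\end{align*}
So $J^n$ is bounded and tends weakly to zero, uniformly in $t$.

Let $\vartheta_n$ be the smooth mean zero solution of $2\nabla\cdot(\varrho_n\nabla\vartheta_n)=-\nabla\cdot J^n$. It is bounded in $H^1$. If $t_n\to t$, every weak limit $\vartheta$ of $\vartheta_n(t_n)$ solves $\nabla\cdot(\varrho(t)\nabla\vartheta)=0$, and so vanishes. By Rellich's theorem, $\vartheta_n\to0$ in $C(I;L^2)$.

The function $u=\sqrt{\varrho_n}\,e^{i(\Theta_n+\vartheta_n)}$ is therefore close to $u_*$, and it satisfies the continuity equation exactly. Hence $\Phi=-(i\partial_tu+\Delta u+|u|^2u)/u$ is smooth and real.
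\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{PDE}}]
We first show that $\dist(u_*,\cs_0)=0$ for every $u_*$ as in Lemma \ref{track}. By that lemma we may assume $u_*\in\cs_\Phi$, and after a change of phase that $\Phi(t)$ has mean zero. Extend $\Phi$ to a smooth periodic function of $t$. It is then a limit in $CA$ of finite sums
$$\Phi_J=\sum_{j=1}^JA_j\cos(\xi_j\cdot x-\tau_jt+\vartheta_j),\qquad A_j>0,\quad\xi_j\in\Z^3\setminus\{0\}.$$
By Lemma \ref{stab}, $\dist(u_*,\cs_{\Phi_J})\to0$.

Apply Theorem \ref{amp} with
$$\Psi=A_j\big(1+\cos(\xi_j\cdot x+\vartheta_j)\big),\qquad v=\tau_j\xi_j/|\xi_j|^2,\qquad e\perp\xi_j.$$
The constant $A_j$ only changes a phase, so $\cs_{\Phi_j}$ lies in the closure of $\cs_{\Phi_{j-1}}$. By induction, $\cs_{\Phi_J}$ lies in the closure of $\cs_0$. This proves the claim.

It remains to match the norm $\mu=\n{u_*}_{L^2}$ exactly. Apply the claim to $(1-\ve)u_*$. We obtain a smooth solution of $\cw_0(u)=0$ with
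$$\dist(u,u_*)\le2\ve\mu,\qquad(1-2\ve)\mu<\n{u}_{L^2}<\mu.$$
Let $w_0$ be a Fourier truncation of $u$ of high order. Let $w_1=ae^{-ia^2t}$, where $a^2=\mu^2-\n{w_0(0)}_{L^2}^2\le4\ve\mu^2$. Take $\ell_0=0$, and $\ell_1\neq0$ orthogonal to no nonzero frequency of $|w_0|^2$. In Lemma \ref{fast} we then have $f_1=0$, and $f_0$ is as small as we like. Lemma \ref{stab} gives a smooth solution of norm exactly $\mu$, at distance $O(\sqrt\ve)$ from $u_*$.
\end{proof}

\subsection{The many-body limit}\label{S33}
We return to Lebesgue measure and to equation \eqref{NLS}. Its energy is $\ce(\varphi)=\int|\nabla\varphi|^2+\frac g2|\varphi|^4$.

\begin{lemma}\label{energy}
For every $E\in\R$, the smooth normalized $\varphi$ with $\ce(\varphi)=E$ are dense in the unit sphere of $L^2$. For each such $\varphi$ we have $\lra{\varphi^{\otimes N},N^{-1}H_N\varphi^{\otimes N}}\to E$. If $\beta<2/3$, then also $\n{(N^{-1}H_N-E)\varphi^{\otimes N}}_{L^2}\to0$.
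\end{lemma}

\begin{proof}
Let $\varphi_0$ be smooth and normalized, and let $\chi$ be a bump function. The functions $\varphi_0+\lambda^{5/4}\chi(\lambda x)$ and $\varphi_0+\lambda^{-1/2}e^{i\lambda x_1}$ tend to $\varphi_0$ in $L^2$ as the integer $\lambda\to\infty$. After normalization, their energies tend to $-\infty$ and $+\infty$ respectively. The intermediate value theorem on the normalized segment between them proves the density.

The convergence of the expectation follows from $V_N*|\varphi|^2\to g|\varphi|^2$. In a product state, terms involving disjoint sets of particles are uncorrelated. So the variance of $N^{-1}H_N$ is $O(N^{-1}+N^{-2}\n{V_N}_{L^2}^2)=O(N^{-1}+N^{3\beta-2})$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{main}}]
By Theorem \ref{PDE}, there are smooth normalized solutions $\phi_j$ on $[-j,j]$ within $1/j$ of $\phi$, up to a phase. By Lemma \ref{mf}, for fixed $j$ the evolution of $\phi_j(0)^{\otimes N}$ condenses in $\phi_j(t)$, uniformly on $[-j,j]$. Letting $j=j(N)\to\infty$ slowly enough gives product data for which \eqref{BEC} holds.

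To obtain $(iii)$, use Lemma \ref{energy} to choose a smooth normalized $\varphi_j$, not parallel to $\phi_j(0)$, with
$$(1-j^{-1})\ce(\phi_j(0))+j^{-1}\ce(\varphi_j)=E .$$
Let $\psi_N^j$ be the normalization of $(1-j^{-1})^{1/2}\phi_j(0)^{\otimes N}+j^{-1/2}\varphi_j^{\otimes N}$. The cross terms in its norm and its energy contain the factor $\lra{\phi_j(0),\varphi_j}^{N-2}$, so they vanish as $N\to\infty$. Hence its energy per particle tends to $E$. For large $N$ it is within $Cj^{-1/2}$ of $\phi_j(0)^{\otimes N}$ in norm, and the evolution preserves this distance. The same diagonal choice finishes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{moments}}]
We first note that for every normalized $\varphi_0\in L^2$ there are data that satisfy $(i)$ and $(iii')$ and condense in $\varphi_0$. Indeed, take smooth normalized $\varphi_l\to\varphi_0$ with $\ce(\varphi_l)=0$. By Lemma \ref{energy}, the projection $\mathbf 1_{[-N,N]}(H_N)$ changes $\varphi_l^{\otimes N}$ by $o(1)$ as $N\to\infty$. Normalize, and let $l\to\infty$ slowly. For the second assertion of the theorem, omit the projection.

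Let $\phi$ be any smooth normalized solution on $[0,T]$. Choose a continuous curve $\phi_*$ in the unit sphere with $\phi_*(0)=\phi(0)$ and $\phi_*(T)\perp\phi(T)$. Let $\phi_j$ approximate $\phi_*$ as in Theorem \ref{PDE}. After multiplication by constant phases, $\phi_j(0)\to\phi(0)$ in $L^2$. For each $j$, take admissible data $\psi_N^j$ that condense in $\phi_j(0)$.

Suppose that all but finitely many $\phi_j$ are mean-field stable. Then $e^{-iTH_N}\psi_N^j$ condenses in $\phi_j(T)$ for all large $j$. A slow diagonal sequence $\psi_N^{j(N)}$ is admissible, condenses in $\phi(0)$ at time $0$, and condenses in $\phi_*(T)$ at time $T$. So $\phi$ is not mean-field stable.

Thus either $\phi$ or infinitely many $\phi_j$ fail to be mean-field stable. In both cases $\phi(0)$ lies in the closure of the set in the theorem. Finally, the initial values of smooth normalized solutions on $[0,T]$ are dense in the sphere, again by Theorem \ref{PDE}.
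\end{proof}

\appendix
\section{Basic stability facts and approximation lemmas}

\begin{lemma}\label{stab}
Let $\Phi$ be smooth and real, and let $U$ be smooth or a polynomial, with $\n{U}_{CA}+\n{\Phi}_{CA}\le L$. There is $C=C(L,T)$ with the following property. If $\n{\cw_\Phi(U)}_*\le1/C$, then the solution of $\cw_\Phi(u)=0$ with $u(0)=U(0)$ exists on $I$, is smooth, and satisfies $\n{u-U}_{CA}\le C\n{\cw_\Phi(U)}_*$.
\end{lemma}

\begin{proof}
The group $e^{it\Delta}$ is isometric on the algebra $A$, so the equation is locally well-posed in $A$. As long as $\n{u-U}_A\le2$, Duhamel's formula gives
$$\n{(u-U)(t)}_A\le\n{\cw_\Phi(U)}_*+C_L\int_0^t\n{u-U}_A\,dt' .$$
Gronwall's inequality and continuity give existence on $I$ and the bound. The norms $\n{\lra k^s\hat u}_{\ell^1}$ satisfy linear Gronwall inequalities, with coefficients controlled by $\n{u}_A$ and by $\Phi$. So $u$ stays smooth.
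\end{proof}

\begin{lemma}\label{quasi}
The functions with $[h]<\infty$ form a complete metric space under $[h-h']$. There is $k_0=k_0(p)$ such that
$$\n{h}_{L^\infty}^p\le[h]\le C\n{h}_{C^{k_0}}^p,\qquad\Big[\int_0^th\Big]\le C[h],\qquad[f]\le C\n{f}_{C^{k_0}(I\times\T^3)}^p .$$
Moreover, every such $h$ can be written on $I$ as $\sum_jc_jt^{l_j}e^{2in_jt}$, with $0\le l_j\le m$, $n_j\in\Z$ and $\sum|c_j|^p\le C[h]$.
\end{lemma}

\begin{proof}
The first inequality holds because $p\le1$. If $\sum_i[h_i]<\infty$, concatenating representations shows that $\sum h_i$ converges, which gives completeness. The bounds by $C^{k_0}$ norms follow by extending periodically in $t$ and expanding in a Fourier series.

It suffices to prove the remaining claims for $h=e^{i\tau t}$, uniformly in $\tau$. The primitive is explicit for $|\tau|\ge1$, and it is bounded in $C^{k_0}$ for $|\tau|\le1$.

For the last claim we may remove a factor $e^{2int}$ and assume $|\tau|\le1$. Let $\sum_{l\le m}a_l(t')t^l$ be the algebraic polynomial in $t$ that agrees with $e^{i\tau t}$ at $t',t'+\pi,\dots,t'+m\pi$. Choose $\chi\in C_c^\infty(-\pi,\pi)$ with $\sum_j\chi(t-j\pi)=1$. For $t\in I$, only the indices $0\le j\le m$ contribute to this sum. Hence
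$$e^{i\tau t}=\sum_{l=0}^mt^l\sum_{j\in\Z}(\chi a_l)(t-j\pi),\qquad t\in I.$$
The inner sums are $\pi$-periodic, and bounded in $C^{k_0}$ uniformly in $|\tau|\le1$. Expanding them in Fourier series proves the claim.
\end{proof}

The last lemma is the periodic form of a result of Nam and Napi\'orkowski \cite{NN1}, and we follow their method. It is used only for Theorem \ref{main}.

\begin{lemma}\label{mf}
Let $0<\beta<1/3$, and let $\phi$ be a smooth normalized solution of \eqref{NLS} on $[-T,T]$. If $\psi_N(0)=\phi(0)^{\otimes N}$, then \eqref{BEC} holds for every $k$, uniformly on $[-T,T]$.
\end{lemma}

\begin{proof}
Let $\varphi$ solve the Hartree equation $i\partial_t\varphi=h\varphi$, $\varphi(0)=\phi(0)$, where
$$h=-\Delta+V_N*|\varphi|^2-\tfrac12\lra{\varphi,(V_N*|\varphi|^2)\varphi}.$$
Since $\n{V_N}_{L^1}\le C$, Gronwall's inequality shows that $\varphi\to\phi$ in $C([-T,T];H^4)$, up to a phase. In particular $\varphi$ and $\partial_t\varphi$ are bounded in $A$.

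Write $\psi_N=\sum_n\varphi^{\otimes(N-n)}\otimes_s\Xi_N^{(n)}$, with $\Xi_N$ in the Fock space over $\{\varphi\}^\perp$. Let $\mathcal N$ be the number operator. By the algebraic identity of \cite{LNS}, $\Xi_N$ evolves under the compression to $\mathcal N\le N$ of $\mathbb H+\mathcal R$, where
$$\mathbb H=d\Gamma(h+K_1)+\frac12\iint\big(K_2(x,y)a_x^*a_y^*+\text{h.c.}\big).$$
Here $K_1$ and $K_2$ are the kernels $\varphi(x)V_N(x-y)\bar\varphi(y)$ and $\varphi(x)V_N(x-y)\varphi(y)$, projected onto $\{\varphi\}^\perp$. Both are bounded in operator norm.

The remainder $\mathcal R$ consists of linear, quadratic, cubic and quartic terms. Relative to $(\mathcal N+1)^2$, they are bounded respectively by
$$CN^{-1/2}\n{V_N}_{L^1},\qquad CN^{-1}\n{V_N}_{L^2},\qquad CN^{-1/2}\n{V_N}_{L^2},\qquad CN^{-1}\n{V_N}_{L^\infty},$$
with $C$ depending on $\n{\varphi}_{L^\infty}$. These bounds, as in \cite[Proposition 3]{NN1}, use neither the sign of $V$ nor the underlying space. They give
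\begin{equation}\label{rem}
\n{\mathcal R\Xi}\le CN^{(3\beta-1)/2}\n{(\mathcal N+1)^2\Xi}.
\end{equation}

Let $\Xi(t)$ be the evolution of the vacuum under $\mathbb H$. It stays in the Fock space over $\{\varphi(t)\}^\perp$ and is quasi-free, so $\lra{\mathcal N^4}_\Xi\le C(1+\lra{\mathcal N}_\Xi)^4$ \cite[Proposition 4 and Lemma 5]{NN1}. We check that $\lra{\mathcal N}_\Xi$ is bounded on the torus.

Write the solution of $i\partial_tf=(h+K_1)f+K_2\bar f$ as $e^{it\Delta}(\mathsf Uf_0+\mathsf V\bar f_0)$. Then $\lra{\mathcal N}_\Xi=\n{\mathsf V}_{HS}^2$, and
$$i\dot{\mathsf U}=B_1\mathsf U+B_2\bar{\mathsf V},\qquad i\dot{\mathsf V}=B_1\mathsf V+B_2\bar{\mathsf U}.$$
The operators $B_1,B_2$ are bounded, and $B_2$ has the matrix $e^{it(|k|^2+|l|^2)}\hat K_2(k,l)$.

The projections change $K_2$ by an operator of bounded rank and norm. Without them, $\hat K_2$ and $\partial_t\hat K_2$ are bounded by $F_t(k+l)$, where $\n{F_t}_{\ell^2}\le C$. Since $\sum_k\lra k^{-4}<\infty$, integration by parts shows that $\mathsf B=\int_0^tB_2$ is bounded in Hilbert-Schmidt norm. Now
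$$i\partial_t(\mathsf V+i\mathsf B\bar{\mathsf U})=B_1\mathsf V-\mathsf B\,\partial_t\bar{\mathsf U},$$
and Gronwall's inequality gives $\n{\mathsf V}_{HS}\le C$.

Finally, compare $\Xi_N$ with $\mathbf 1_{\mathcal N\le N}\Xi$. The truncation causes an error of at most $CN^{-1}\n{V_N}_{L^2}\n{\mathcal N^2\Xi}$ in the equation. With \eqref{rem}, Duhamel's formula gives $\n{\Xi_N-\Xi}\to0$. Therefore $1-\lra{\varphi,\gamma_N^{(1)}\varphi}=\lra{\mathcal N/N}_{\Xi_N}\to0$ uniformly in $t$, which implies \eqref{BEC} for every $k$.
\end{proof}

\end{document}
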